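# Hartshorne's conjecture for Fano manifolds of large dimension or large index

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb P^N$ be a smooth complex variety of dimension $n$ and codimension $c$. We prove that $X$ is a complete intersection in each of the following cases:

- $X$ is Fano or Calabi–Yau and $n\ge c\cdot\max\{C,c\}$, where $C$ is an absolute constant.
- $-K_X=iH$ with $i>(N+1)/2$ or $i>(3n+2)/4$. Both inequalities are sharp.
- $X$ is cut out by equations of degree at most $d$, where $d\ge3$, and $n\ge dc$.

We also settle the case left open in Watanabe's classification of quadratic manifolds with $n=2c-1$.

## 1. Introduction

Throughout, $X\subset\mathbb P^N$ is a smooth irreducible complex projective variety of dimension $n$ and codimension $c\ge1$. Its hyperplane class is $H$ and its normal bundle is $\mathcal N$.

Hartshorne [Ha] conjectured that $X$ is a complete intersection if $n\ge 2c+1$. Ionescu and Russo [IR2] proved this when $X$ is cut out by quadrics, and singled out Fano manifolds as the natural next case. Watanabe [Wa] classified the quadratic manifolds with $n=2c-1$, up to one undecided case. Beyond quadrics, the best results known to me are the following.

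- **Fano manifolds.** If $c=2$ and $n\ge4$, Fano and Calabi–Yau manifolds are complete intersections. This is due to Ballico–Chiantini [BC], building on Ran [Ra]; see also Park [Pa]. For $c\ge3$ the statement was open even when $n$ is arbitrarily large compared with $c$.
- **Large index.** Manifolds with $-K_X=iH$ and $i\ge n-2$ are classified [KO, Fu, Mu].
- **Small degree.** Improving on [BEL, Pa], Fedorov [Fe] recently proved the Barth–Ionescu conjecture: a nondegenerate $X$ with $\deg X\le n-1$ is a complete intersection or $G(2,5)\subset\mathbb P^9$.
- **Equations of degree at most $d$, with $d\ge3$.** Park [Pa, Cor. 4.2] showed that $X$ is a complete intersection if
$$n+1\ge(c-1)\sum_{j=2}^{d-1}\binom{c+j-1}{j}+\binom{c+1}{2}.$$
The right side is a polynomial of degree $d$ in $c$.

Our first theorem proves the Fano case in every codimension, once the dimension is large.

**Theorem A.** *There is an absolute constant $C$ with the following property. If $-K_X=iH$ with $i\ge0$, and*
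$$n\ge Cc\qquad\text{and}\qquad n\ge c^2-i(c-1),$$
*then $X$ is a complete intersection.*

This covers every Fano or Calabi–Yau manifold with $n\ge c\cdot\max\{C,c\}$. It also covers every Fano manifold of index at least $c$ with $n\ge Cc$.

For large index we obtain sharp statements, with no separate hypothesis on the codimension.

**Theorem B.** *Suppose $-K_X=iH$ for an integer $i$. Then $X$ is a complete intersection if either*

1. *$i>(N+1)/2$, or*
2. *$i>(3n+2)/4$.*

The Grassmannian $G(2,5)\subset\mathbb P^9$ and the spinor tenfold $S^{10}\subset\mathbb P^{15}$ attain equality in both bounds, and they are not complete intersections. Part (2) classifies, for every $a$, the Fano manifolds of coindex $a$ and dimension at least $4a-1$ whose fundamental divisor is very ample.

**Theorem C.** *Suppose $X$ is cut out scheme-theoretically by equations of degree at most $d$, where $d\ge3$. If $n\ge dc$, then $X$ is a complete intersection.*

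For cubics the bound is $n\ge 3c$. The previous bound was about $c^3/2$, and the conjectured one is $2c+1$.

**Theorem D.** *Case (iv) of [Wa, Theorem 1.2] does not occur. Hence a nondegenerate quadratic manifold with $n=2c-1$ is a complete intersection, the Segre threefold $\mathbb P^1\times\mathbb P^2$, or a hyperplane section of $G(2,5)$ or of $S^{10}$.*

The Fano case in the full range $n\ge2c+1$ remains open. The constant $C$ comes from a compactness argument and is not computed.

**Methods and credit.** Theorems B and C follow from a splitting theorem for nef bundles (§3). Its key step extends the hard Lefschetz argument of Bloch and Gieseker [BG] by means of the decomposition theorem.

Theorem A needs a different method. An analytic and arithmetic argument shows that the Chern roots of $\mathcal N$ are integers (§4). Multisecant lines then show that the equations predicted by Riemann–Roch cut out $X$ (§5).

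In codimension two, multisecants were used by Ran [Ra], and positivity was combined with the Schwarzenberger conditions by Holme and Schneider [HS]. A related use of those conditions appears in [DR]. Three of our steps also occur in [Fe]: the ampleness of $\mathcal N(-1)$ via Zak's theorem, reading Chern roots off an extremal ray, and comparing Hilbert functions with a complete intersection.

## 2. Preliminaries

The Barth–Larsen theorem [La, §3.2] states that $\pi_j(\mathbb P^N,X)=0$ for $j\le n-c+1$. In particular, $H^j(\mathbb P^N,\mathbb Z)\cong H^j(X,\mathbb Z)$ for $j\le n-c$.

We say that a bundle of rank $r$ has *ambient Chern classes* if its total Chern class in rational cohomology is $\prod_{j=1}^r(1+x_jH)$, where $x_1,\dots,x_r\in\mathbb C$ are the roots of a monic integer polynomial. We call these numbers its *Chern roots*.

The bundle $E=\mathcal N(-1)$ is globally generated. If $n\ge3c$, Barth–Larsen shows that $\operatorname{Pic}X=\mathbb ZH$ and that $E$ has ambient Chern classes. Write $-K_X=iH$. By adjunction and the self-intersection formula, the Chern roots of $E$ satisfy
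$$\sum_j x_j=n+1-i,\qquad \prod_j(1+x_j)=\deg X. \tag{2.1}$$

We use two facts about a smooth projective variety $M$.

**Length inequality** [Wi2]. Suppose every rational curve in a $K_M$-negative extremal ray has anticanonical degree at least $\ell$. Then the nontrivial fibres of the contraction of that ray have dimension at least $\ell-1$.

**Lefschetz theorem for a morphism** [dCM, §2.1]. Let $\varphi:M\to Y$ be a surjective morphism to a projective variety, and let $\zeta$ be the pullback of an ample rational class. Put
$$Y_k=\{y:\dim\varphi^{-1}(y)=k\},\qquad \delta=\max_{Y_k\neq\emptyset}\,(2k+\dim Y_k)-\dim M.$$
Then
$$\zeta^j:H^l(M,\mathbb Q)\to H^{l+2j}(M,\mathbb Q)\quad\text{is injective if } l+j\le\dim M-\delta. \tag{2.2}$$
Indeed, $R\varphi_*\mathbb Q[\dim M]=\bigoplus_{|b|\le\delta}P^b[-b]$ with $P^b$ perverse, and hard Lefschetz for $\zeta$ holds on each $H^*(Y,P^b)$.

## 3. A splitting theorem, and Theorems B and C

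**Theorem 3.1.** *Let $X$ be a Fano manifold of dimension $n$ with $\operatorname{Pic}X=\mathbb ZH$, $H$ ample, and $-K_X=iH$. Let $\mathcal E$ be a nef bundle of rank $r$ with ambient Chern classes and $c_1(\mathcal E)=bH$. If*
$$n\ge2r-1\qquad\text{and}\qquad i-b\ge r+1,$$
*then $\mathcal E$ is a direct sum of line bundles.*

*Proof.* We use induction on $r$, and may assume $r\ge2$. Let $M=\mathbb P(\mathcal E)$ be the bundle of one-dimensional quotients, with tautological class $\xi$. The class
$$-K_M=r\xi+(i-b)H$$
is ample, so $M$ is Fano of Picard number two.

Let $\tau\ge0$ be maximal such that $\zeta=\xi-\tau H$ is nef. Then $\tau$ is rational, and a multiple of $\zeta$ defines an extremal contraction $\varphi:M\to Y$. The class $H$ is ample on the fibres of $\varphi$, so these fibres map finitely to $X$.

*Step 1: $\tau$ is an integer Chern root.* By the length inequality, some fibre has dimension at least $i-b-1\ge r$. Restrict the relation $\prod_j(\xi-x_jH)=0$ to this fibre. It gives $\prod_j(\tau-x_j)=0$. So $\tau$ is a Chern root. It is rational and an algebraic integer, hence an integer.

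*Step 2: some fibre of $\varphi$ has dimension $n$.* Let $e\ge1$ be the multiplicity of the root $\tau$, and write
$$\prod_j(\xi-x_jH)=\zeta^eP(H,\zeta).$$
Here $P$ is homogeneous of degree $r-e$, monic in $\zeta$, and not divisible by $\zeta$. By the projective bundle formula, $H$ and $\zeta$ generate the subring
$$R=\mathbb Q[H,\zeta]/(H^{n+1},\zeta^eP)\subset H^*(M,\mathbb Q),$$
and the intersection pairing on $R$ is perfect.

The class $P\in H^{2r-2e}(M,\mathbb Q)$ is nonzero and is killed by $\zeta^e$. So (2.2) gives $2r-e>n+r-1-\delta$, that is, $\delta\ge n-r+e$. Hence there is a $k$ such that, with $s=\dim Y_k$,
$$2k+s\ge2n+e-1. \tag{3.1}$$
Since $k+s\le n+r-1$, we also get $k\ge n-r+e$.

Choose a closed irreducible $T\subset M$ of dimension $k+s$ with $\dim\varphi(T)=s$. Integration over $T$ is represented on $R$ by a homogeneous polynomial $G(H,\zeta)$ of degree $n+r-1-k-s$. We have $\zeta^{s+1}\cdot T=0$ and $\zeta^sH^k\cdot T>0$. Therefore
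$$\zeta^{s+1}G=0\quad\text{and}\quad\zeta^sG\ne0\qquad\text{in }R.$$

The degree of $\zeta^{s+1}G$ is $n+r-k\le2r-e\le n$. The relation $H^{n+1}=0$ plays no role in this degree, so $\zeta^eP$ divides $\zeta^{s+1}G$ in the polynomial ring. It follows that $P$ divides $G$. Since $\zeta^sG\neq0$ in $R$, we must have $s\le e-1$. Now (3.1) gives $k\ge n$.

*Step 3: $\mathcal E'=\mathcal E(-\tau)$ has a trivial quotient.* An $n$-dimensional component of a fibre is finite and surjective over $X$. On it, the pullback of $\mathcal E'$ has a torsion line bundle as a quotient. Passing to a further cover, we obtain a finite Galois cover $g:X'\to X$, with $X'$ normal and irreducible and with group $\Gamma$, such that
$$V=\operatorname{Hom}(g^*\mathcal E',\mathcal O_{X'})\ne0.$$

A nonzero map from a nef bundle to the structure sheaf is surjective. Otherwise, its restriction to a suitable curve would give a quotient of negative degree. So $V$ injects into every fibre of $(g^*\mathcal E')^\vee$.

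Consequently, any element of $\Gamma$ with a fixed point acts trivially on $V$. Let $\Gamma_0$ be the kernel of the action on $V$. Then $X'/\Gamma_0\to X$ is étale. Fano manifolds are simply connected, so $\Gamma_0=\Gamma$. Thus $V=\operatorname{Hom}(\mathcal E',\mathcal O_X)$, and we obtain an exact sequence
$$0\to\mathcal K\to\mathcal E\to\mathcal O_X(\tau)\to0.$$

*Step 4: induction.* Contraction with the map $\mathcal E'\to\mathcal O_X$ exhibits $\mathcal K(-\tau)$ as a quotient of the nef bundle $\bigwedge^2\mathcal E'$. Hence $\mathcal K$ is nef. It has ambient Chern classes and $c_1(\mathcal K)=(b-\tau)H$, so it splits by induction. Kodaira vanishing gives $H^1(X,\mathcal O_X(t))=0$ for every $t$, so the extension splits too. ∎

Faltings [Fa] proved that $X$ is a complete intersection if $n\ge c$ and $\mathcal N$ splits. In the two cases where we use this, it also follows from Proposition 5.1 below.

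**Proof of Theorem C.** We have $n\ge3c$, so §2 applies. The bundle $\mathcal N^\vee(d)$ is globally generated. Its first Chern class is $bH$, where $b=cd-(N+1-i)\ge0$. Hence
$$i-b=N+1-cd\ge c+1.$$
In particular $X$ is Fano. By Theorem 3.1, $\mathcal N$ splits. ∎

**Proof of Theorem B.** Replacing $\mathbb P^N$ by the span of $X$, we may assume that $X$ is nondegenerate. Linear spaces are complete intersections, so we may still assume $c\ge1$.

(1) Put $a=n+1-i$, so that $c_1(E)=aH$. The hypothesis says that $i-a\ge c+1$.

We first show that $E$ is ample, as in [Fe, Lemma 1.3]. The conormal variety $\mathbb P(E)$ is Fano, with anticanonical class $c\xi+(i-a)H$. If $\xi$ is not ample, it vanishes on an extremal ray. By the length inequality, the map from $\mathbb P(E)$ to the dual projective space then has a fibre of dimension at least $c$. So some hyperplane is tangent to $X$ along a set of dimension at least $c$. Zak's theorem on tangencies [Za, Ch. I] bounds this dimension by $c-1$, a contradiction.

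By Mori's theorem, $X$ contains a rational curve of anticanonical degree at most $n+1<2i$. This curve is a line. Restricting the ample bundle $E$ to it gives $a\ge c$. Therefore
$$n=a+i-1\ge2a+c\ge3c.$$
Now §2 and Theorem 3.1 apply to $E$, so $\mathcal N$ splits.

(2) If $i\ge n$, then $X$ is a linear space or a quadric [KO]. Otherwise $n\ge7$ and $i>(n+2)/2$. Then $X$ has Picard number one [Wi1] and contains a line, so $\operatorname{Pic}X=\mathbb ZH$.

Since $i>2n/3$, two general points of $X$ lie on a conic in $X$ [HK, Thm. 3.14]. For such a manifold, the secant defect $\delta_X=2n+1-\dim\operatorname{Sec}X$ satisfies $\delta_X\ge2i-n$ [IR1, Prop. 3.2]. Thus $\delta_X>n/2$, and Zak's linear normality theorem [Za, Ch. II] gives $\operatorname{Sec}X=\mathbb P^N$. Hence
$$N+1=2n+2-\delta_X\le3n+2-2i<2i,$$
and part (1) applies. ∎

## 4. The Chern roots are integers

**Proposition 4.1.** *There is an absolute constant $C\ge3$ such that, if $n\ge Cc$ and $i\ge0$, the Chern roots $x_1,\dots,x_c$ of $E$ are integers.*

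We write $s_\lambda$, $h_l$ and $e_l$ for the Schur, complete and elementary symmetric polynomials [Ma]. Put $m=\lfloor(n-c)/2\rfloor$ and $D=\deg X$.

**Lemma 4.2.** *Assume $n\ge3c$, and let $B\in\mathbb Q[x]$ be integer-valued.*

1. *If $|\lambda|\le n$, then $s_\lambda(x_1,\dots,x_c)\ge0$.*
2. *If $\deg B\le m$, then $\sum_jB(x_j)\in\mathbb Z$.*
3. *If $\deg B\le n$, then $\sum_jB(x_j)\in\mathbb Z[1/D]$.*

*Proof.* Part (1) is the nonnegativity of the Schur classes of a globally generated bundle [La, §8.3].

For the other parts, it suffices to treat $\beta_k=\sum_j\binom{x_j}{k}$. Put $t=[\mathcal O(1)]-1$ in $K$-theory. Then
$$\operatorname{ch}E=\sum_je^{x_jH}=\sum_k\beta_k\operatorname{ch}(t)^k.$$
By Barth–Larsen, a linear inclusion $\mathbb P^m\to\mathbb P^N$ is homotopic to a continuous map into $X$. Pull $E$ back along this map. The topological $K$-group of $\mathbb P^m$ has $\mathbb Z$-basis $1,t,\dots,t^m$, which gives (2).

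For $k\le n$, Riemann–Roch gives
$$\chi(X,E\,t^{n-k})=D\beta_k+\sum_{l<k}\beta_l\,\chi(X,t^{n-k+l}).$$
Part (3) follows by induction on $k$. ∎

Suppose Proposition 4.1 is false. Then there is a sequence of varieties with $i\ge0$ and $c/n\to0$, each having a non-integer Chern root. All limits and all $O$ and $o$ symbols in this section refer to this sequence. We pass to subsequences freely.

### 4.1. Location of the roots

**Lemma 4.3.** *After passing to a subsequence, the following hold.*

1. *For each $\varepsilon>0$, the number of $j$ with $|x_j|>\varepsilon n$ is bounded.*
2. *$\max_j\operatorname{dist}(x_j/n,[0,1])\to0$.*

*Proof.* Put $z_j=x_j/(n+1)$, ordered by decreasing modulus, and put $z_j=0$ for $j>c$. By (2.1) and Lemma 4.2(1), we have $0\le e_1(z)\le1$.

Let $f^\lambda$ be the number of standard tableaux of shape $\lambda$. The identity $e_1^l=\sum_{|\lambda|=l}f^\lambda s_\lambda$ gives
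$$0\le s_\lambda(z)\le1/f^\lambda\qquad(|\lambda|\le n). \tag{4.1}$$

*Step 1: $\limsup|z_r|\le1/r$ for each fixed $r$.* We may assume $c\ge r$. Put $k=\lfloor n/r\rfloor-c$, which eventually exceeds $c$. Consider multiplication by $w^k$ on $\mathbb C[w]/\prod_{j\le c}(w-z_j)$, in the basis $1,w,\dots,w^{c-1}$.

Take an $r\times r$ minor of this operator, with row set $S$ and column set $S'$ in $\{0,\dots,c-1\}$. Up to sign, it is the determinant of the $c$ vectors $w^{k+s}$ for $s\in S'$ and $w^s$ for $s\notin S$. By the bialternant formula it equals $\pm s_\lambda(z)$, where
$$\lambda_r\ge k-c,\qquad |\lambda|\le r(k+c)\le n.$$

So $\lambda$ contains the rectangle with $r$ rows of length $k-c$. By the hook formula, this rectangle has $r^{rk}e^{o(n)}$ standard tableaux. The $r$-th exterior power of our operator has $(z_1\cdots z_r)^k$ as an eigenvalue, and (4.1) bounds its entries. Hence
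$$|z_1\cdots z_r|^k\le\binom cr r^{-rk}e^{o(n)}.$$
Taking $rk$-th roots proves Step 1, and with it (1).

By a diagonal argument we may assume that $z_j\to y_j$ for every $j$, where $|y_j|\le1/j$.

*Step 2: if $|y_r|>|y_{r+1}|$, then $s_\mu(y_1,\dots,y_r)\ge0$ for every partition $\mu$.* We may assume that $\mu$ has at most $r$ rows. Fix $\rho$ with $|y_{r+1}|<\rho<|y_r|$, and put
$$k=\lfloor n/(2r)\rfloor,\qquad P(w)=\prod_{j\le r}(w-z_j),\qquad G(w)=\prod_{r<j\le c}(1-z_j/w)^{-1}.$$
Uniformly for $|w|\ge\rho$, we have $\log|G(w)|=O(c)=o(n)$.

For a function $\psi$ holomorphic near $z_1,\dots,z_r$, let $L(\psi)$ be the sum of the residues of $\psi/P$ at these points. This depends only on the class of $\psi$ in $\mathbb C[w]/(P)$, and $L(w^{l+r-1})=h_l(z_1,\dots,z_r)$.

The number $h_l(z)$ is the sum of all finite residues of $w^{l+r-1}G/P$. Estimating the residues inside $|w|=\rho$ by a contour integral, we get
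$$h_l(z)=L(w^{l+r-1}G)+O(\rho^le^{o(n)}).$$

Let $T$ be the matrix of multiplication by $w$ on $\mathbb C[w]/(P)$, in the monomial basis. The Jacobi–Trudi matrix of the partition $(k^r)+\mu$ therefore has the form
$$\big(h_{k+\mu_a-a+b}(z)\big)_{1\le a,b\le r}=U\,T^kG(T)+U'.$$
Here $U=\big(h_{\mu_a-a+b}(z_1,\dots,z_r)\big)$ is bounded, and the entries of $U'$ have modulus at most $\rho^ke^{o(n)}$.

The determinant of the first summand is $A\cdot s_\mu(z_1,\dots,z_r)$, where
$$A=\prod_{j\le r}z_j^kG(z_j),\qquad |A|=|y_1\cdots y_r|^ke^{o(n)}.$$

The matrices $T$ converge to a matrix with eigenvalues $y_1,\dots,y_r$. By the spectral radius formula, $\|\bigwedge^qT^k\|\le|y_1\cdots y_q|^ke^{o(n)}$. By Cauchy's formula, $\|G(T)\|\le e^{o(n)}$.

Expand the determinant of the sum in complementary minors. Every term involving $U'$ has modulus at most
$$|y_1\cdots y_q|^k\rho^{(r-q)k}e^{o(n)}$$
for some $q<r$, and this is $o(|A|)$. Hence
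$$s_{(k^r)+\mu}(z)=A\,\big(s_\mu(y_1,\dots,y_r)+o(1)\big).$$
The left side is nonnegative by (4.1). Dividing by the same formula for $\mu=\emptyset$ proves Step 2.

*Step 3.* In the situation of Step 2, consider the Toeplitz matrix $\big(e_{b-a}(y_1,\dots,y_r)\big)$. Its nonzero minors are skew Schur polynomials, so they are nonnegative. By the Aissen–Schoenberg–Whitney theorem [ASW], a polynomial whose coefficients form a totally nonnegative Toeplitz matrix has only real nonpositive zeros. Applying this to $\prod_{j\le r}(1+y_jt)$ gives $y_1,\dots,y_r>0$.

Since $y_j\to0$, every nonzero $y_j$ has $j\le r$ for some $r$ with $|y_r|>|y_{r+1}|$. So all the $y_j$ lie in $[0,1]$. Together with Step 1, this proves (2). ∎

### 4.2. Proof of Proposition 4.1

Let $\alpha_1,\dots,\alpha_u$ be the distinct non-integer roots, with multiplicities $\nu_1,\dots,\nu_u$. They form a nonempty Galois-stable set of algebraic integers. The integer roots contribute integers to the sums in Lemma 4.2. So parts (2) and (3) of that lemma also hold for
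$$\Lambda(B)=\sum_j\nu_jB(\alpha_j).$$

We have the determinant identity
$$\det\left(\Lambda\Big(B\tbinom xa\tbinom xb\Big)\right)_{0\le a,b<u}=\Delta\prod_jB(\alpha_j),\qquad 
\Delta=\prod_j\nu_j\cdot\frac{\prod_{j<l}(\alpha_j-\alpha_l)^2}{\prod_{a<u}(a!)^2}.$$
Thus, for integer-valued $B$,
$$\Delta\prod_jB(\alpha_j)\in
\begin{cases}\mathbb Z&\text{if }\deg B\le m-2u,\\ \mathbb Z[1/D]&\text{if }\deg B\le n-2u.\end{cases} \tag{4.2}$$

In particular, $\Delta$ is a nonzero integer. Eventually $|\alpha_j-\alpha_l|\le2n$, so $|\Delta|\le c^u(2en/u)^{2u^2}$. Since $u\le c=o(n)$, this gives
$$\log|\Delta|=o(un). \tag{4.3}$$

We also need an estimate for binomial coefficients. Fix $\theta\in[0,1]$ and $\varepsilon>0$. Stirling's formula and Riemann sums give, as $K\to\infty$ and uniformly for $|w/K-\theta|\le\varepsilon$,
$$\frac1K\log\left|\binom wK\right|\le1+\int_0^1\log(|\theta-t|+\varepsilon)\,dt+o(1). \tag{4.4}$$
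As $\varepsilon\to0$, the main term tends to $-\eta(\theta)$, where
$$\eta(\theta)=-\theta\log\theta-(1-\theta)\log(1-\theta).$$

We may assume that $u\to\infty$ or that $u$ is constant.

**Case 1: $u\to\infty$.** Take $K=\lfloor n/4\rfloor$ and $B=\binom{x+\lfloor K/2\rfloor}{K}$. We have $\eta(1/2)=\log2>1/2$. So by (4.4) there is an $\varepsilon>0$ such that, eventually, $|B(\alpha)|\le e^{-K/2}$ whenever $|\alpha|\le\varepsilon n$.

By Lemma 4.3, this applies to all but boundedly many $\alpha_j$. The others satisfy $|B(\alpha_j)|\le e^{O(n)}$. No $B(\alpha_j)$ is zero, so (4.2) and (4.3) give
$$1\le\Big|\Delta\prod_jB(\alpha_j)\Big|\le\exp\big(-uK/2+o(un)+O(n)\big).$$
The right side tends to $0$, a contradiction.

**Case 2: $u$ is constant.** Put $K=\lfloor6n/5\rfloor$ and
$$\Theta=\prod_{j=1}^u\binom{\alpha_j+\lfloor n/10\rfloor}{K}\in\mathbb Q\setminus\{0\}.$$
By Lemma 4.3, all limit points of $(\alpha_j+\lfloor n/10\rfloor)/K$ lie in $[1/12,11/12]$. Since $\frac65\eta(1/12)=0.344\ldots>\frac13$, estimate (4.4) gives, eventually,
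$$|\Theta|\le e^{-un/3}. \tag{4.5}$$

We now bound the denominator of $\Theta$. The number $(K!)^u\Theta$ is an integer, so only primes $p\le K$ matter. Put
$$L_p=\begin{cases}m-2u&\text{if }p\mid D,\\ n-2u&\text{if }p\nmid D.\end{cases}$$

*Primes $p\le L_p$.* The largest multiple of $p$ not exceeding $L_p$ is greater than $L_p/2\ge(1/4-o(1))n$. So we can write $K=k_1+\dots+k_q$, where $q\le5$, every $k_l\le L_p$, and $p$ divides $k_1,\dots,k_{q-1}$. With $M_p=K!/\prod_l k_l!$, we have
$$M_p\binom xK=\prod_{l=1}^q\binom{x-k_1-\dots-k_{l-1}}{k_l}.$$
Applying (4.2) to each factor gives
$$v_p(\Theta)\ge-5v_p(\Delta)-u\,v_p(M_p).$$

By Legendre's formula and the choice of the $k_l$, we have $v_p(M_p)=0$ if $p>\sqrt K$, and $p^{v_p(M_p)}\le K^4$ in all cases. These primes therefore contribute at most $|\Delta|^5K^{4u\sqrt K}=e^{o(n)}$ to the denominator.

*Primes $p>L_p$ dividing $D$.* By (2.1), such a prime divides one of the following nonzero integers:

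- the product $\prod_{j\le u}(1+\alpha_j)$;
- a number $1+x_j$, where $x_j$ is an integer root with $|x_j|>n/3$.

By Lemma 4.3 there are boundedly many of these integers, each of size $n^{O(1)}$. So there are boundedly many such primes. Each has $v_p(K!)\le2$, so together they contribute $n^{O(1)}$.

*Primes $p>L_p$ not dividing $D$.* These lie in $(n-2u,K]$ and have $v_p(K!)=1$. By the prime number theorem, they contribute at most $e^{un/5+o(n)}$.

Altogether $|\Theta|\ge e^{-un/5-o(n)}$, which contradicts (4.5). ∎

## 5. From Chern roots to equations

**Proposition 5.1.** *Suppose that $n\ge3c$, that $i\ge0$, and that $n\ge c^2-i(c-1)$. If the Chern roots of $\mathcal N$ are integers, then $X$ is a complete intersection.*

Propositions 4.1 and 5.1 together prove Theorem A.

*Proof.* Let $d_1\le\dots\le d_c$ be the Chern roots of $\mathcal N$. The Chern classes of $E$ are nonnegative, so $\prod_l(t+d_l-1)>0$ for $t>0$. Hence every $d_l\ge1$.

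By (2.1), $\sum_l d_l=N+1-i$. The hypothesis then gives $cd_c\ge N+1-i>c(c+1-i)$, so $i+d_c\ge c+2$. Equivalently,
$$N-1-(d_1+\dots+d_{c-1})\ge c. \tag{5.1}$$

Let $S$ be the homogeneous coordinate ring of $\mathbb P^N$, and let $I$ be the ideal of $X$. We construct inductively forms $f_1,\dots,f_j\in I$ of degrees $d_1,\dots,d_j$ whose differentials are independent at every point of $X$.

Given such forms, let $W=V(f_1,\dots,f_j)$, with $W=\mathbb P^N$ if $j=0$. Every component of $W$ has dimension at least $n\ge c$, so it meets $X$. Also, $W$ is smooth of codimension $j$ along the connected variety $X$. So $W$ is an irreducible and generically reduced complete intersection, and $(f_1,\dots,f_j)$ is prime.

If $j=c$, then $W=X$ and we are done. Suppose $j<c$, and put $k=d_{j+1}$ and $r=c-j$. The bundle $\mathcal N_{X/W}$ has rank $r$ and Chern roots $d_{j+1},\dots,d_c$.

*Step 1: a new equation.* By Riemann–Roch, $X$ has the same Hilbert polynomial as a smooth complete intersection of type $(d_1,\dots,d_c)$. Since $i\ge0$, Kodaira vanishing applies to $\mathcal O(k)$ on both varieties. So $h^0(\mathcal O_X(k))$ is the coefficient of $q^k$ in
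$$\frac{\prod_{l=1}^c(1-q^{d_l})}{(1-q)^{N+1}}.$$
This coefficient is strictly smaller than $\dim\big(S/(f_1,\dots,f_j)\big)_k$. Hence some $f\in I_k$ does not vanish identically on $W$.

It remains to show that $df\in H^0(\mathcal N_{X/W}^\vee(k))$ has no zeros. We can then take $f_{j+1}=f$.

*Step 2: a complete family of multisecants.* Choose $p\in W$ with $f(p)\ne0$. Choose coordinates $(T:v)$, with $v\in\mathbb C^N$, such that $p=(1:0)$. Scale $f$ so that $f(T,v)$ is monic in $T$.

Let $\widehat F\subset\mathbb C^N\setminus\{0\}$ be the set of $v$ for which the line $\ell_v$ through $p$ and $(0:v)$ lies in $W$. It is defined by $\sigma=d_1+\dots+d_j$ homogeneous equations. By (5.1), the union of these lines has dimension at least $N-\sigma>c$, so it meets $X$.

Let $\kappa$ be the maximal length of $\ell_v\cap X$ for $v\in\widehat F$. Then $1\le\kappa\le k$, because $f$ does not vanish identically on $\ell_v$. Define
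$$\widehat M=\{(v,g):\ v\in\widehat F,\ g\in\mathbb C[T]\text{ monic of degree }\kappa,\ g\mid a(T,v)\text{ for all }a\in I\}.$$
This is a nonempty closed subset of $\widehat F\times\mathbb A^\kappa$.

Near any finite subset of $X$, the subscheme $X\subset W$ is cut out by $r$ forms. Divisibility of each of these forms by $g$ imposes $\kappa$ equations. So $\widehat M$ is locally defined by $\kappa r$ equations, and
$$\dim\widehat M\ge N-\sigma-\kappa(r-1).$$

Let $\widehat Z=\{(t,v,g):(v,g)\in\widehat M,\ g(t)=0\}$, with its reduced structure. It is finite over $\widehat F$, because $g$ divides the monic polynomial $f(T,v)$. The group $\mathbb C^*$ acts freely on $\widehat Z$ by scaling $t$, $v$ and the roots of $g$. The quotient $Z$ is projective, and $(t,v,g)\mapsto(t:v)$ defines a finite morphism $\pi:Z\to X$. Since $\kappa\le d_{j+1}$, inequality (5.1) gives
$$\dim Z\ge N-1-\sigma-\kappa(r-1)\ge c. \tag{5.2}$$

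*Step 3: $\kappa=k$.* For $a\in I$, write $a(T,v)=g(T)\,q_a(T)$ and put $\Phi(a)=q_a(t)$. This is a regular function on $\widehat Z$. If $a$ is homogeneous, then $\Phi(a)$ has weight $\deg a-\kappa$.

The map $\Phi$ is $S$-linear, and it kills $I^2$ and $f_1,\dots,f_j$. So it defines a homomorphism
$$\Phi:\pi^*\mathcal N_{X/W}^\vee\to\pi^*\mathcal O_X(-\kappa).$$
This homomorphism is surjective. Indeed, if $q_a(t)=0$ for all $a\in I$, then $(T-t)g$ divides every $a(T,v)$, contradicting the maximality of $\kappa$.

The top Chern class of $\pi^*\mathcal N_{X/W}(-\kappa)$ therefore vanishes:
$$\prod_{l>j}(d_l-\kappa)\cdot\pi^*H^r=0.$$
By (5.2), $\pi^*H^r\ne0$. So $\kappa=d_l$ for some $l>j$. Since $\kappa\le k=d_{j+1}$, we get $\kappa=k$.

*Step 4: $df$ has no zeros.* We now have $g=f(T,v)$, so $\Phi(f)=1$. Hence $df$ has no zeros on $\pi(Z)$.

Suppose $df$ has a zero. Then its zero locus has a component $B$ of some codimension $b\le r\le c$ in $X$. By Barth–Larsen, $[B]$ is a positive multiple of $H^b$. So $\pi^*[B]\ne0$ by (5.2). This is impossible, because $B$ is disjoint from $\pi(Z)$. ∎

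## 6. Proof of Theorem D

Suppose $X\subset\mathbb P(V)=\mathbb P^{17}$ is as in [Wa, Theorem 1.2(iv)], where $\mathbb P(V)$ denotes the space of lines in $V$. Thus $X$ is quadratic and is not a complete intersection, with $n=11$, $c=6$ and $i=8$. By [Wa, Prop. 5.2], $\operatorname{ch}_2(T_X)=H^2$.

Let $G=\mathcal N^\vee(1)\subset V^\vee\otimes\mathcal O_X$. Its fibre at $x$ is the annihilator of the affine tangent space $\widehat T_x$. The Euler and normal sequences give
$$c_1(G)=-4H,\qquad\operatorname{ch}_2(G)=H^2. \tag{6.1}$$

Let $I_2$ be the space of quadrics containing $X$. Differentiation gives a surjection $I_2\otimes\mathcal O_X\to G(1)$. Its kernel is nonzero, because $X$ is not a complete intersection. The total space of the kernel is the smooth variety
$$\mathcal Y=\{(x,Q):dQ(x)=0\}.$$
Let $Q\neq0$ be a general point of the image of $\mathcal Y\to I_2$. Let $J\subset I_2$ be the tangent space to this image at $Q$, and let $s$ be the codimension of $J$.

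Let $\Sigma\subset X$ be a connected component of the fibre over $Q$. By generic smoothness, $\Sigma$ is smooth, and the differential of $\mathcal Y\to I_2$ has image $J$ at every point of $\Sigma$. It follows that the derivative $T_X|_\Sigma\to G(1)|_\Sigma$ of the section $dQ$ has cokernel $(I_2/J)\otimes\mathcal O_\Sigma$. Its kernel is $T_\Sigma$, so $\dim\Sigma=5+s$.

View $Q$ as a linear map $V\to V^\vee$. The image of the derivative above, twisted by $\mathcal O(-1)$, is the bundle $A$ with fibres $A_x=Q(\widehat T_x)$. So on $\Sigma$ we have
$$0\to A\to G|_\Sigma\to\mathcal O_\Sigma(-1)^{\oplus s}\to0. \tag{6.2}$$

The space $U=Q(V)$ carries the nondegenerate form $\langle Qv,Qw\rangle=Q(v,w)$. For this form, $A_x^\perp=U\cap G_x\supset A_x$. Hence $A^\perp/A$ is a subbundle of $\mathcal O_\Sigma(-1)^{\oplus s}$. It is self-dual, so it has degree zero. A nonzero subbundle of $\mathcal O_\Sigma(-1)^{\oplus s}$ has negative degree, so $A=A^\perp$.

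We thus have an exact sequence $0\to A\to U\otimes\mathcal O_\Sigma\to A^\vee\to0$, which gives $\operatorname{ch}_2(A)=0$. Comparing (6.1) with (6.2) gives $s=2$. Consequently
$$\dim\Sigma=7,\qquad\operatorname{rank}A=4,\qquad\dim U=8,\qquad c_1(A)=-2H.$$

Since $\det A^\vee$ is ample, $x\mapsto A_x$ is a finite morphism from $\Sigma$ to the variety of maximal isotropic subspaces of $U$. That variety has dimension $6$, while $\dim\Sigma=7$. This contradiction proves the theorem. ∎
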